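\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\Bi}{\mathrm{Bi}}
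\newcommand{\pr}[1]{|#1\rangle\langle #1|}

\title[The two-electron atom at the critical charge]{Tunneling and the singularity of the two-electron atom at the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two-electron atom is studied near the critical nuclear charge, at which its groundstate energy reaches the essential spectrum. We prove that the energy is smooth but not analytic at this point, and we find the asymptotics of its Taylor coefficients. Below the critical charge, the groundstate turns into a resonance whose width obeys Gamow's law with a positive prefactor. This disproves a conjecture made by Stillinger in 1966 on the $1/Z$ expansion. The proof combines an Airy profile at the exit of the Coulomb barrier with an Agmon estimate whose weight depends on the energy.
\end{abstract}

\maketitle

\section{Introduction and motivation}

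\subsection{About the critical charge}

Our subject is the atom with two electrons and a fixed nucleus of charge $Z$, that is, after rescaling, the operator
\[
H(\lambda)=-\frac12\Delta_x-\frac12\Delta_y-\frac1{|x|}-\frac1{|y|}+\lambda W\,,\qquad W=\frac1{|x-y|}\,,\qquad \lambda=\frac1Z\,,
\]
with domain $H^2(\R^6)$. For $\lambda\geq0$, its essential spectrum is $[-\frac12,+\infty)$. The bottom $E(\lambda)$ of its spectrum is a simple isolated eigenvalue, analytic in $\lambda$, until $\lambda$ reaches the critical value
\[
\lambda_c=\sup\{\lambda\geq 0 : E(\lambda)<-\tfrac12\}\,.
\]
Numerically, $\lambda_c\approx1.0977$, see \cite{EBMD14}. We want to know whether $E$ can be continued analytically through $\lambda_c$ and, if not, what its singularity is.

The question comes from the $1/Z$ expansion $E(\lambda)=\sum E_n\lambda^n$, which has a positive radius of convergence $\lambda_*$ by Kato's theory, see the survey \cite{Simon17}. In 1966, Stillinger \cite{Stillinger} inferred from the first coefficients that $\lambda_*>\lambda_c$. He conjectured that the groundstate survives beyond $\lambda_c$ as an eigenvalue embedded in the continuum. Reinhardt \cite{Reinhardt} argued against this, using complex scaling. Baker, Freund, Hill and Morgan \cite{BFHM90} computed about four hundred coefficients, concluded that $\lambda_*=\lambda_c$, and proposed the law
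\begin{equation}\label{eq.BFHM}
E_n\sim Cn^{p}e^{-\alpha\sqrt n}\lambda_c^{-n}\,,\qquad\alpha>0\,.
\end{equation}
A resonance was computed for $\lambda>\lambda_c$ in \cite{DI98}. Other numerical studies have described the energy by a Puiseux series with exponent $\frac32$, either at the critical charge \cite{GT11} or, following Stillinger, beyond it \cite{TLO16}.

On the rigorous side, M. and T. Hoffmann-Ostenhof and Simon \cite{HHS83} proved that $H(\lambda_c)$ still has a groundstate. It follows that $E$ reaches $-\frac12$ with a non-zero slope, see \cite{Simon77}. This existence theorem was extended to more electrons in \cite{Gridnev,BFLS14}, and the stretched exponential decay of the critical groundstate was studied in \cite{HJL19}. Resolvents at thresholds with a repulsive long-range tail are analyzed in \cite{Yafaev} for one particle and in \cite{SW24} for several. To our knowledge, the analyticity of $E$ at $\lambda_c$ had been neither proved nor disproved.

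\subsection{The problem under consideration}

We use the following known facts.
\begin{enumerate}[--]
\item We have $1<\lambda_c\leq2$, see \cite{Bethe,Lieb}.
\item The number $-\frac12$ is an eigenvalue of $H(\lambda_c)$, see \cite{HHS83}. By the Perron--Frobenius theorem, it is simple and has a positive normalized eigenfunction $\psi$.
\item The function $\psi$ is bounded and locally Lipschitz \cite{Kato57}. It satisfies the Harnack inequality on unit balls with a uniform constant \cite{AS82}, so that
\begin{equation}\label{eq.Harnack}
|\ln\psi(x,y)|\leq C(1+|x|+|y|)\,.
\end{equation}
\end{enumerate}
Let $\cH\subset L^2(\R^6)$ be the space of functions that are symmetric in $(x,y)$ and invariant under simultaneous rotations of $x$ and $y$. It contains the groundstate for $0\leq\lambda\leq\lambda_c$. We denote by $\Omega(x)=\pi^{-1/2}e^{-|x|}$ the groundstate of hydrogen, and we let
\[
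q_c=\lambda_c-1\,,\qquad a=\langle\psi,W\psi\rangle\,,\qquad b=\pi q_c\sqrt{2/a}\,.
\]

\begin{theorem}\label{thm.main}
The limit
\begin{equation}\label{eq.A}
A=\lim_{|x|\to+\infty}|x|^{\frac34}e^{\sqrt{8q_c|x|}}\int_{\R^3}\Omega(y)\psi(x,y)\dd y
\end{equation}
exists and is positive. With $\gamma=8\pi\sqrt{2q_c}\,A^2$, the following holds for some $\delta>0$.
\begin{enumerate}[\rm(i)]
\item The function $E$ is $\mathscr C^\infty$ on $[0,\lambda_c]$ and, as $n\to+\infty$,
\begin{equation}\label{eq.en}
e_n:=\frac{E^{(n)}(\lambda_c^-)}{n!}=-\frac\gamma\pi\,\frac{(2n-1)!}{b^{2n}}\,\big(1+o(1)\big)\,.
\end{equation}
In particular, $E|_{[0,\lambda_c)}$ has no holomorphic extension to a neighborhood of $\lambda_c$, and $\lambda_*\leq\lambda_c$.
\item The function $t\mapsto E(\lambda_c+t)$ extends from the ray $\arg t=\pi$ to a bounded holomorphic function $F$ on the sector
\[
\{0<|t|<\delta\,,\ -\delta<\arg t<2\pi+\delta\}
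\]
of the Riemann surface of the logarithm. For $\arg t=0$, the number $F(t)$ is a resonance of $H(\lambda_c+t)$ and, as $t\to0$,
\begin{equation}\label{eq.Gamow}
\Gamma(t):=-2\,\Im F(t)=\gamma\,e^{-b/\sqrt t}\big(1+o(1)\big)\,.
\end{equation}
\item For $\lambda_c<\lambda<\lambda_c+\delta$, the restriction of $H(\lambda)$ to $\cH$ has no eigenvalue below $-\frac12+\delta$.
\end{enumerate}
\end{theorem}

In (ii), the resonance is obtained as a pole of the continuation, from the upper half-plane, of $z\mapsto\langle\Omega\otimes\Omega,(H(\lambda)-z)^{-1}\Omega\otimes\Omega\rangle$.

\begin{remark}
Items (i) and (iii) disprove both parts of Stillinger's conjecture. Item (i) also excludes a convergent Puiseux expansion at $\lambda_c$, and we deduce from it in Section \ref{sec.4} that \eqref{eq.BFHM} is false. We do not prove the reverse inequality $\lambda_*\geq\lambda_c$, which concerns possible singularities away from $\lambda_c$.

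The mechanism is a tunneling effect. Since $\lambda_c>1$, a distant electron is repelled by the rest of the atom, and it has to cross a Coulomb barrier to escape. The exponential in \eqref{eq.Gamow} is the one predicted by Gamow's theory \cite{Gamow}, and this picture is familiar in the physics literature, see \cite{DI98,EBMD14}. To justify it, we follow the strategy that Guedes Bonthonneau, Morin and Raymond \cite{GMR26} developed for one-dimensional linear wells. It has two components:
\begin{enumerate}[--]
\item the WKB Ansatz is replaced by Langer's Airy profile \cite{Langer,Olver}, which remains valid across the turning point;
\item the Agmon weight is computed at the actual energy instead of the limiting one, so that only a small power is lost in the decay estimate.
\end{enumerate}
In our problem, the turning point goes to infinity and the second electron creates a non-local potential. The loss turns out to be $r^{1/3}$, while the non-local potential decays like $r^{-4}$. This is why the first Ansatz is enough to reach the prefactor.
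\end{remark}

\subsection{Organization of the article}
In Section \ref{sec.2}, we reduce the problem to the half-line and state the three propositions on which Theorem \ref{thm.main} rests. They are proved in Section \ref{sec.3}, which ends with the proof of the theorem. Section \ref{sec.4} draws consequences for the $1/Z$ expansion and for the divergent series $\sum e_nt^n$.

\section{Main insights}\label{sec.2}

We write the energy as $-\frac12+\eps$, and we let $q=\lambda-1$ and $t=\lambda-\lambda_c$. The pair $(\lambda,\eps)$ always lies in a small neighborhood of $(\lambda_c,0)$. Scalar products are linear in the second variable.

\subsection{An operator on the half-line}

We use the Feshbach projection of \cite{HOS62}. For $u\in L^2(\R_+)$, let
\[
\tilde u(x)=\frac{u(|x|)}{\sqrt{4\pi}\,|x|}\,,\qquad Ju=\frac{\tilde u\otimes\Omega+\Omega\otimes\tilde u}{\sqrt2}\,,\qquad \Pi=(1-\pr\Omega)^{\otimes2}\,.
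\]
We have $\Omega=\tilde\omega$ with $\omega(r)=2re^{-r}$, and
\[
\cH=\mathrm{Ran}\,J\oplus\Pi\cH\,,\qquad J^*J=1+\pr\omega\,,\qquad J^*(\Omega\otimes\Omega)=\sqrt2\,\omega\,.
\]
The projection $\Pi$ commutes with $H(0)$, and the second eigenvalue of hydrogen is $-\frac18$. Therefore, the operator
\[
B=H(0)+\tfrac12-\eps+\lambda\Pi W\Pi+1-\Pi
\]
commutes with $\Pi$ and satisfies $B\geq\frac14$ at $(\lambda_c,0)$. For complex $(\lambda,\eps)$ near this point, we may thus define
\[
\sR=B^{-1}\Pi\,,\qquad T=J-\lambda\sR WJ\,.
\]
We have $(H(0)+\frac12)J=J(-\frac12\partial_r^2-\frac1r)$, and $J^*WJ$ is computed by Newton's theorem. This gives, for $u\in H^2\cap H^1_0(\R_+)$,
\begin{equation}\label{eq.Feshbach}
\Pi\big(H(\lambda)+\tfrac12-\eps\big)Tu=0\,,\qquad J^*\big(H(\lambda)+\tfrac12-\eps\big)Tu=\sL u\,,
\end{equation}
where
\begin{gather}
\sL=L-\eps+K\,,\qquad L=-\frac12\partial_r^2+\frac qr\,,\notag\\
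K=-\lambda\Big(1+\frac1r\Big)e^{-2r}+\lambda X-\Big(\frac12+\eps\Big)\pr\omega-\lambda^2J^*W\sR WJ\,,\label{eq.K}
\end{gather}
and $X$ has the kernel $\omega(r)\omega(s)/\max(r,s)$. The first equation in \eqref{eq.Feshbach} determines the component of an eigenfunction in $\Pi\cH$. Hence $T$ maps $\ker\sL$ bijectively onto $\cH\cap\ker(H(\lambda)+\frac12-\eps)$. In particular, at $(\lambda_c,0)$, we have $\psi=Tu_c$ with $\sL u_c=0$, and
\[
c_0:=\langle\omega,u_c\rangle=2^{-\frac12}\langle\Omega\otimes\Omega,\psi\rangle>0\,.
\]
For real parameters, differentiating $\sL=J^*(H(\lambda)+\frac12-\eps)J-\lambda^2J^*W\sR WJ$ yields
\begin{equation}\label{eq.FH}
\partial_\eps\sL=-T^*T\,,\qquad\partial_\lambda\sL=T^*WT\,.
\end{equation}

\subsection{Airy profile and Agmon estimate}

Let $\lambda$ be real and $\eps\geq0$. The Agmon distance of $L$ at the energy $\eps$ is
\[
S(r)=\int_0^r\sqrt{2\Big(\frac qs-\eps\Big)_+}\dd s\leq\sqrt{8qr}\,.
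\]
For $\eps>0$, we let $k=\sqrt{2\eps}$ and $\eta=q/k$. At the turning point $r_*=q/\eps$, we have $S(r_*)=\pi\eta$, whereas $\sqrt{8qr_*}=4\eta$. The weight that governs the decay of $\psi$ would thus give a wrong exponent in \eqref{eq.Gamow}. As in \cite{GMR26}, the energy has to stay in the weight.

We consider two solutions $\varphi$ and $\chi$ of $(L-\eps)u=0$, normalized by $\varphi(0)=0$, $\varphi'(0)=1$ and $\chi(0)=1$. For $\eps=0$, they are
\begin{equation}\label{eq.Bessel}
\varphi(r)=\sqrt{\frac r{2q}}\,I_1(\sqrt{8qr})\,,\qquad\chi(r)=\sqrt{8qr}\,K_1(\sqrt{8qr})\,.
\end{equation}
For $\eps>0$, they are given by the regular and outgoing Coulomb wave functions, see \cite[\S\S33.2, 33.5]{DLMF}:
\[
\varphi(r)=\frac{\mathsf F_0(\eta,kr)}{kC_\eta}\,,\qquad\chi(r)=C_\eta\mathsf H^+_0(\eta,kr)\,,\qquad C_\eta^2=\frac{2\pi\eta}{e^{2\pi\eta}-1}\,.
\]
We write $\varphi_c,\chi_c$ for these functions at $(\lambda_c,0)$. The operator $G$ with kernel
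\begin{equation}\label{eq.G}
G(r,s)=2\varphi(\min(r,s))\,\chi(\max(r,s))
\end{equation}
is a right inverse of $L-\eps$. Since $\Im\mathsf H_0^+=\mathsf F_0$, we have, for $\eps>0$,
\begin{equation}\label{eq.ImG}
\Im G(r,s)=\frac{4\pi q}{e^{2\pi\eta}-1}\,\varphi(r)\varphi(s)\,.
\end{equation}
For $\eps\notin[0,+\infty)$, we let $G=(L-\eps)^{-1}:H^{-1}(\R_+)\to H^1_0(\R_+)$.

The Airy profile provides bounds that are uniform as $r_*\to+\infty$.

\begin{proposition}\label{prop.Green}
There exists $C>0$ such that, for real $(\lambda,\eps)$ near $(\lambda_c,0)$ with $\eps\geq0$, and for all $r,s>0$,
\[
|\varphi(r)|\leq Cr^{\frac13}e^{S(r)}\,,\qquad|G(r,s)|\leq C(rs)^{\frac13}e^{-|S(r)-S(s)|}\,.
\]
Moreover, $\varphi\to\varphi_c$ and $\chi\to\chi_c$ locally uniformly on $[0,+\infty)$ as $(\lambda,\eps)\to(\lambda_c,0)$.
\end{proposition}

To remove the kernel of $\sL$, we add $\pr\omega$ to it. We then introduce
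\[
\rho(r)=r^{-\frac12}(1+r)^{-\frac32}\,,\qquad\sK=\rho^{-1}(K+\pr\omega)\rho^{-1}\,,\qquad\sG=\rho\,G\rho\,,\qquad g=\rho^{-1}\omega\,.
\]
Note that $r^{1/3}\rho\in L^2(\R_+)$. The operator $\sK$ is bounded, see Lemma \ref{lem.K}, and
\begin{equation}\label{eq.BS}
(\sL+\pr\omega)\,G\rho\tau=\rho\,(1+\sK\sG)\tau\,.
\end{equation}
The next estimate plays the role of \cite[Proposition 2.1]{GMR26}.

\begin{proposition}\label{prop.Agmon}
There exists $C>0$ such that, for real $(\lambda,\eps)$ near $(\lambda_c,0)$ with $\eps\geq0$, and for all $\tau\in L^2(\R_+)$,
\[
\|e^S\tau\|\leq C\|e^S(1+\sK\sG)\tau\|+C\|\tau\|\,,\qquad|(G\rho\tau)(r)|\leq Cr^{\frac13}e^{-S(r)}\|e^S\tau\|\,.
\]
\end{proposition}

\subsection{A scalar equation for the energy}

When $1+\sK\sG$ is invertible, we let
\begin{equation}\label{eq.m}
\tau=(1+\sK\sG)^{-1}g\,,\qquad v=G\rho\tau\,,\qquad m=\langle\omega,v\rangle=\langle g,\sG\tau\rangle\,.
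\end{equation}
By \eqref{eq.BS}, we have $\sL v=(1-m)\omega$. Eigenvalues and resonances will therefore be found by solving $m=1$.

\begin{proposition}\label{prop.m}
There exist $\delta_0,\vartheta>0$ such that $m$, defined by \eqref{eq.m} for real $\lambda$ and $\arg\eps=\pi$, extends holomorphically to
\[
|\lambda-\lambda_c|<\delta_0\,,\qquad0<|\eps|<\delta_0\,,\qquad-\tfrac\vartheta2<\arg\eps<2\pi+\tfrac\vartheta2\,,
\]
with the following properties.
\begin{enumerate}[\rm(a)]
\item On this set, $c_0^2(m-1)=\eps-at+\cO(|\eps|^2+|t|^2)$.
\item Let $\lambda$ be real. For $0<\arg\eps<\pi$, we have
\[
\big\langle\Omega\otimes\Omega,(H(\lambda)+\tfrac12-\eps)^{-1}\Omega\otimes\Omega\big\rangle=\frac{2m}{1-m}\,.
\]
If $\arg\eps\in\{0,\pi\}$ and $-\frac12+\eps$ is an eigenvalue of $H(\lambda)$ in $\cH$, then $m=1$.
\item As $(\lambda,\eps)\to(\lambda_c,0)$ with $\lambda$ real and $\arg\eps=0$,
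\[
c_0^2\,\Im m=\frac\gamma2\,e^{-2\pi q/\sqrt{2\eps}}\big(1+o(1)\big)\,.
\]
\end{enumerate}
\end{proposition}

The tunneling effect is contained in (c). By \eqref{eq.ImG}, $\Im m$ is an explicit multiple of $|\int\varphi\rho\tau|^2$. The function $\varphi$ grows like $e^S$, and Proposition \ref{prop.Agmon} gives the decay of $\tau$ needed to pass to the limit in this integral.

\section{Analysis near the threshold}\label{sec.3}

\subsection{The non-local potential}

For real $\theta$, let $U_\theta u(r)=e^{\theta/2}u(e^\theta r)$. The following lemma relies on the arguments of Balslev--Combes \cite{BC71} and Combes--Thomas \cite{CT73}.

\begin{lemma}\label{lem.K}
The family $\sK_\theta=\rho^{-1}U_\theta(K+\pr\omega)U_\theta^{-1}\rho^{-1}$ extends to a holomorphic family of bounded operators on $L^2(\R_+)$, for $(\theta,\lambda,\eps)$ near $(0,\lambda_c,0)$. For real $(\lambda,\eps)$, the operator $\sK=\sK_0$ is real and selfadjoint. Moreover, there exist $\kappa,C>0$ such that
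\[
\|e^f\sK e^{-f}\|\leq C
\]
for all $(\lambda,\eps)$ near $(\lambda_c,0)$ and all bounded $\kappa$-Lipschitz functions $f:[0,+\infty)\to\R$.
\end{lemma}

\begin{proof}
We may assume that $f(0)=0$ and $\kappa\leq\frac12$. Since $\rho^{-2}=r(1+r)^3$, the assertions are clear for $\pr\omega$ and for the first three terms of \eqref{eq.K}, which are explicit and decay exponentially.

Let us consider the last term. The projection $\Pi$ annihilates all functions of the form $w\otimes\Omega$ or $\Omega\otimes w$. Thus $\Pi WJ=\Pi Y$, where
\[
Yu(x,y)=\frac{\tilde u(x)d(x,y)+\tilde u(y)d(y,x)}{\sqrt2}\,,\qquad d(x,y)=\Big(\frac1{|x-y|}-\frac1{1+|x|}\Big)\Omega(y)\,.
\]
It follows that $J^*W\sR WJ=Y^{\mathsf t}B^{-1}\Pi Y$, where $\mathsf t$ denotes the transpose. For $|x|\geq1$ and $|y|\leq|x|/2$, the bracket in $d$ is $\cO((1+|y|)|x|^{-2})$. Since $|x-y|^{-2}$ is locally integrable, we get
\[
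\int_{\R^3}\Big|\frac1{|x-y|}-\frac1{1+|x|}\Big|^2e^{-|y|}\dd y\leq C(1+|x|)^{-4}\,.
\]
Therefore $Y\rho^{-1}$ is bounded, and it stays so when $\Omega$ is replaced in $d$ by any function that is $\cO(e^{-|y|/2})$.

A dilation replaces $W$ by $e^{-\theta}W$. It replaces $\Omega$ by $e^{3\theta/2}\Omega(e^\theta\cdot)$ in $J$ and $\Pi$, and hence in $d$, the rank-one projections being written with the bilinear pairing. The dilated operator $B$ is a holomorphic function of $(\theta,\lambda,\eps)$ with values in $\mathcal L(H^1(\R^6),H^{-1}(\R^6))$. It is invertible at $(0,\lambda_c,0)$, and so nearby. This proves the holomorphy. The statement for real parameters follows from \eqref{eq.K}.

Finally, let $\mathsf f(x,y)=f(|x|)+f(|y|)$. We have $\|(e^{\pm f(|\cdot|)}-1)\Omega\|_{H^1}=\cO(\kappa)$, so that $e^{\mathsf f}\Pi e^{-\mathsf f}-\Pi=\cO(\kappa)$ on $L^2$ and on $H^1$. Since $|\nabla\mathsf f|\leq2\kappa$ and $W:H^1\to L^2$ is bounded, we infer that $e^{\mathsf f}Be^{-\mathsf f}-B=\cO(\kappa)$ in $\mathcal L(H^1,H^{-1})$. For small $\kappa$, the operator $e^{\mathsf f}B^{-1}\Pi e^{-\mathsf f}$ is then uniformly bounded on $L^2$. To conclude, we observe that $e^{\pm\mathsf f}Ye^{\mp f}$ is the operator $Y$ with $\Omega$ replaced by $e^{\pm f(|\cdot|)}\Omega$.
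\end{proof}

\subsection{The Airy profile}

\begin{proof}[Proof of Proposition \ref{prop.Green}]
For the bounds, it is enough to show that
\begin{equation}\label{eq.phichi}
|\varphi(r)|\leq C\min(r,r^{\frac13})e^{S(r)}\,,\qquad|\chi(r)|\leq C(1+r)^{\frac13}e^{-S(r)}\,.
\end{equation}
For $\eps=0$, these bounds and the continuity in $\lambda$ follow from \eqref{eq.Bessel}. Let $\eps>0$. In the variable $\sigma=r/r_*$, the equation becomes
\[
-h^2\partial_\sigma^2u+(\sigma^{-1}-1)u=0\,,\qquad h=(2\eta)^{-1}\,.
\]
We introduce the phase
\[
\zeta(\sigma)=\begin{cases}
\big(\frac32\int_\sigma^1\sqrt{s^{-1}-1}\dd s\big)^{\frac23}&\mbox{ if }\sigma\leq1\,,\\[3pt]
-\big(\frac32\int_1^\sigma\sqrt{1-s^{-1}}\dd s\big)^{\frac23}&\mbox{ if }\sigma\geq1\,.
\end{cases}
\]
The turning point is simple, so $\zeta$ is smooth on $(0,+\infty)$ and $\zeta'<0$, see \cite[Chapter 11]{Olver} or \cite[Lemma 3.4]{GMR26}. Near $0$, $\sqrt\sigma\,|\zeta'|$ is a smooth positive function of $\sqrt\sigma$. Near infinity, $|\zeta'|$ is comparable to $\sigma^{-1/3}$ and each derivative gains a factor $\sigma^{-1}$. Hence $|\zeta'|^{1/2}(|\zeta'|^{-1/2})''=\cO(\sigma^{-2})$ on $(0,+\infty)$.

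Let $z(r)=h^{-2/3}\zeta(r/r_*)$, so that $zz'^2=2(q/r-\eps)$ and $\frac23z_+^{3/2}=S(r_*)-S$. Our approximate solutions are
\[
w_+=e^{S(r_*)}|z'|^{-\frac12}\Ai(z)\,,\qquad w_-=e^{-S(r_*)}|z'|^{-\frac12}(\Bi+i\Ai)(z)\,.
\]
They satisfy $w_+'w_--w_+w_-'=1/\pi$ and
\[
w_\pm''=\big(2(q/r-\eps)+\mathsf e\big)w_\pm\,,\qquad\mathsf e=|z'|^{\frac12}\big(|z'|^{-\frac12}\big)''\,.
\]
By scaling, $|\mathsf e(r)|\leq Cr^{-2}$ with $C$ independent of the parameters. The usual bounds on the Airy functions give
\[
|w_\pm|\leq C\mu\,e^{\pm S}\,,\qquad\mu=|z'|^{-\frac12}(1+|z|)^{-\frac14}\,.
\]
Outside $[r_*/2,2r_*]$, we have $\mu\leq|2(q/r-\eps)|^{-1/4}\leq Cr^{1/4}$. On this interval, $|z'|$ is comparable to $r_*^{-2/3}$. Thus, for $r\geq1$,
\begin{equation}\label{eq.mu}
\mu(r)\leq Cr^{\frac13}\,,\qquad\int_r^{+\infty}\mu^2|\mathsf e|\dd s\leq Cr^{-\frac13}\,.
\end{equation}

Let $N(r,s)=\pi(w_+(r)w_-(s)-w_-(r)w_+(s))$, so that
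\[
|N(r,s)|\leq C\mu(r)\mu(s)e^{|S(r)-S(s)|}\,.
\]
By variation of constants,
\[
\varphi(r)=\alpha_+w_+(r)+\alpha_-w_-(r)-\int_1^rN(r,s)\mathsf e(s)\varphi(s)\dd s\,.
\]
The coefficients $\alpha_\pm$ are bounded, as are the Cauchy data of $\varphi$ and $w_\pm$ at $r=1$. Since $S$ is non-decreasing, \eqref{eq.mu} and Gr\"onwall's lemma give $|\varphi|\leq C\mu e^S$ on $[1,+\infty)$. On compact sets, $\varphi(r)/r$ is jointly continuous in $(r,\lambda,\eps)$. This proves the assertions on $\varphi$.

In the same way, the Volterra equation
\[
\hat\chi(r)=w_-(r)+\int_r^{+\infty}N(r,s)\mathsf e(s)\hat\chi(s)\dd s
\]
defines an exact solution of $(L-\eps)\hat\chi=0$ such that
\begin{equation}\label{eq.hatchi}
|\hat\chi-w_-|\leq Cr^{-\frac13}\mu\,e^{-S}\qquad\mbox{ on }[1,+\infty)\,.
\end{equation}
Like $w_-$, it is asymptotic to a non-zero multiple of $e^{ikr}r^{-i\eta}$. Therefore $\chi=\hat\chi/\hat\chi(0)$.

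It remains to control $\hat\chi(0)$. As $(\lambda,\eps)\to(\lambda_c,0)$ with $r$ fixed,
\[
\mu(r)\to(r/2q_c)^{\frac14}\,,\qquad w_-(r)\to\pi^{-\frac12}(r/2q_c)^{\frac14}e^{-\sqrt{8q_cr}}\,.
\]
The Frobenius method provides a basis of solutions that is jointly continuous in $(r,\lambda,\eps)$ up to $r=0$. The coordinates of $\hat\chi$ in this basis are bounded, because $\hat\chi$ is bounded on $[1,2]$. By \eqref{eq.hatchi}, each limit point of $\hat\chi$ is a zero-energy solution that is equivalent at infinity to the limit of $w_-$. There is only one such solution, and it is a positive multiple of $\chi_c$. Hence $\hat\chi(0)$ has a positive limit, $\chi\to\chi_c$ locally uniformly, and \eqref{eq.phichi} follows.
\end{proof}

By dominated convergence, we deduce that, in the Hilbert--Schmidt norm,
\begin{equation}\label{eq.Gcont}
\sG(\lambda,\eps)\to\sG(\lambda_c,0)\qquad\mbox{ as }(\lambda,\eps)\to(\lambda_c,0)\,,\quad\lambda\in\R\,,\ \eps\geq0\,.
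\end{equation}

\subsection{Proof of the Agmon estimate}

\begin{proof}[Proof of Proposition \ref{prop.Agmon}]
Let $f=\min(S,n)$. Since $S'\leq\sqrt{2q/r}$, the function $f$ is the sum of a bounded $\kappa$-Lipschitz function and of a function that is bounded uniformly in $(n,\lambda,\eps)$. Lemma \ref{lem.K} gives
\[
\|e^f\tau\|\leq\|e^f(1+\sK\sG)\tau\|+C\|e^f\sG\tau\|\,.
\]
We have $|f(r)-f(s)|\leq|S(r)-S(s)|$. By Proposition \ref{prop.Green}, the kernel of $e^f\sG e^{-f}$ is thus bounded by $C(rs)^{1/3}\rho(r)\rho(s)$. Splitting $\tau$ at $s=R$, we get
\[
\|e^f\sG\tau\|\leq C\|r^{\frac13}\rho\|_{L^2(R,+\infty)}\|e^f\tau\|+Ce^{\sqrt{8qR}}\|\tau\|\,.
\]
For a large fixed $R$, the first term can be absorbed. The first estimate follows by letting $n\to+\infty$. The second one is a consequence of Proposition \ref{prop.Green} and of the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The critical groundstate}

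\begin{lemma}\label{lem.inv}
At $(\lambda_c,0)$, the operator $1+\sK\sG$ is invertible.
\end{lemma}

\begin{proof}
As $\sG$ is compact, we only have to prove injectivity. Assume that $(1+\sK\sG)\tau=0$ and let $u=G\rho\tau$. By Proposition \ref{prop.Agmon}, $u$ decays faster than any power. By \eqref{eq.G}, $u=\cO(r|\ln r|^{1/2})$ near $0$. Thus $u$ and $u/r$ are in $L^2$, and the equation $(\sL+\pr\omega)u=0$ shows that $u\in H^2\cap H^1_0$. Then \eqref{eq.Feshbach} gives
\[
0\leq\langle Tu,(H(\lambda_c)+\tfrac12)Tu\rangle=\langle u,\sL u\rangle=-|\langle\omega,u\rangle|^2\,.
\]
Hence $Tu$ is a multiple of $\psi$, so that $u$ is a multiple of $u_c$, and $\langle\omega,u\rangle=0$. Since $c_0\neq0$, we get $u=0$ and $\tau=0$.
\end{proof}

\begin{lemma}\label{lem.eig}
Let $\lambda$ and $\eps$ be real, and let $u\in H^2\cap H^1_0(\R_+)$ satisfy $\sL u=0$. Then $u=G\rho\tau$ for some $\tau\in L^2(\R_+)$ such that $(1+\sK\sG)\tau=\langle\omega,u\rangle g$.
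\end{lemma}

\begin{proof}
Let $\tau=\rho^{-1}(L-\eps)u=\langle\omega,u\rangle g-\sK\rho u$, which is in $L^2$. We have to check that $u=G\rho\tau$. This is clear for $\eps<0$. For $\eps\geq0$, the difference solves the homogeneous equation and vanishes at $0$, so that $u-G\rho\tau=c\varphi$. If $\eps=0$, then $c=0$ because the left-hand side is $\cO(r^{1/3})$ at infinity. If $\eps>0$, the functions $\varphi$ and $\chi$ are bounded and $\rho\tau\in L^1(1,+\infty)$, so that $G\rho\tau=c'\chi+o(1)$ at infinity. Since $u\to0$ and no non-trivial solution tends to $0$, we again have $c=0$.
\end{proof}

Let $\tau_c=(1+\sK\sG)^{-1}g$ at $(\lambda_c,0)$. By Lemma \ref{lem.eig} and Proposition \ref{prop.Agmon},
\begin{equation}\label{eq.uc}
u_c=c_0\,G\rho\tau_c\,,\qquad e^{\sqrt{8q_cr}}\tau_c\in L^2(\R_+)\,.
\end{equation}
In particular, the real number $M=c_0\int_0^{+\infty}\varphi_c\,\rho\,\tau_c\dd r$ is well defined.

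\begin{lemma}\label{lem.A}
The limit \eqref{eq.A} exists and is positive, and $\gamma=8\pi q_cM^2$.
\end{lemma}

\begin{proof}
By \eqref{eq.uc},
\[
\frac{u_c(r)}{\chi_c(r)}=2c_0\int_0^r\varphi_c\rho\tau_c\dd s+2c_0\frac{\varphi_c(r)}{\chi_c(r)}\int_r^{+\infty}\chi_c\rho\tau_c\dd s\,.
\]
Since $\varphi_c/\chi_c$ is increasing, the last term is bounded by $2c_0\int_r^{+\infty}\varphi_c\rho|\tau_c|$, which tends to $0$. Thus $u_c/\chi_c\to2M$. Moreover,
\[
\int_{\R^3}\Omega(y)\psi(x,y)\dd y=\frac{\tilde u_c(x)+c_0\Omega(x)}{\sqrt2}\,,\qquad\chi_c(r)\sim\sqrt{\frac\pi2}\,(8q_cr)^{\frac14}e^{-\sqrt{8q_cr}}\,.
\]
Therefore $A=\frac12(8q_c)^{1/4}M$, and $\gamma=8\pi q_cM^2$.

To prove that $A>0$, we average $\ln\psi$ over one electron, in the spirit of the lower bounds on the helium groundstate in \cite{HO79,AHHM81}. Let $\Omega_n$ be the normalized product of $\Omega$ with a smooth radial cutoff at scale $n$. Then
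\[
\epsilon_n:=\int_{\R^3}\Big(\frac12|\nabla\Omega_n|^2-\frac{\Omega_n^2}{|y|}\Big)\dd y+\frac12\to0\,.
\]
Let $\ell_n(x)=\int\Omega_n(y)^2\ln\psi(x,y)\dd y$. We test the equation $(H(\lambda_c)+\frac12)\psi=0$ against $\xi(x)\Omega_n(y)^2/\psi$, where $\xi\geq0$ is Lipschitz with compact support. We use the inequalities
\begin{gather*}
\nabla_y\psi\cdot\nabla_y\frac{\Omega_n^2}\psi\leq|\nabla\Omega_n|^2\,,\qquad|\nabla\ell_n|^2\leq\int\Omega_n^2|\nabla_x\ln\psi|^2\dd y\,,\\
\int\frac{\Omega_n(y)^2}{|x-y|}\dd y\leq\frac1{|x|}\,,
\end{gather*}
the last one being Newton's theorem. They give
\[
\int_{\R^3}\Big(\frac12\nabla\xi\cdot\nabla\ell_n-\frac12\xi|\nabla\ell_n|^2+\Big(\frac{q_c}{|x|}+\epsilon_n\Big)\xi\Big)\dd x\geq0\,.
\]
Replacing $\xi$ by $\xi e^{\ell_n}$, we find that $(-\frac12\Delta+q_c/|x|+\epsilon_n)e^{\ell_n}\geq0$ in the sense of distributions. By \eqref{eq.Harnack}, $\ell_n$ converges locally uniformly to the radial function $\ell=\int\Omega^2\ln\psi\dd y$. Hence $(-\frac12\Delta+q_c/|x|)e^\ell\geq0$.

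Choose $c>0$ such that $w=re^{\ell}-c\chi_c$ is non-negative at $r=1$. We have $w''\leq2q_cw/r$ and $\liminf_{+\infty}w\geq0$. If $w$ were negative somewhere in $(1,+\infty)$, it would be concave on the corresponding component of $\{w<0\}$, which is incompatible with its behavior at the endpoints. Thus $re^\ell\geq c\chi_c$ on $[1,+\infty)$. Finally, by Jensen's inequality,
\[
\int\Omega(y)\psi(x,y)\dd y\geq\exp\int\Omega(y)^2\ln\frac{\psi(x,y)}{\Omega(y)}\dd y=c'e^{\ell(x)}
\]
with $c'>0$. This shows that $A>0$.
\end{proof}

\subsection{Continuation around the threshold}

We now use complex scaling \cite{BC71}. Let
\[
L_\theta=-\frac12e^{-2\theta}\partial_r^2+\frac{qe^{-\theta}}r\,.
\]
For small complex $\theta$ and $t$, this operator has a right inverse $G^0_\theta$. Its kernel is $e^{2\theta}$ times the kernel given by \eqref{eq.Bessel} and \eqref{eq.G}, with $q$ replaced by $qe^\theta$. The asymptotics of the Bessel functions give
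\[
|G^0_\theta(r,s)|\leq C(rs)^{\frac14}e^{-c|\sqrt r-\sqrt s|}\,.
\]
Consequently,
\begin{equation}\label{eq.G0}
\|(1+r)^{\frac12}G^0_\theta\rho\|_{\mathrm{HS}}^2\leq C\int_0^{+\infty}\rho(s)^2s^{\frac12}(1+s)^2\dd s<+\infty\,,
\end{equation}
and this Hilbert--Schmidt operator is holomorphic in $(\theta,\lambda)$. By Lemmas \ref{lem.K} and \ref{lem.inv}, we can fix a small $\vartheta>0$ such that, at $(\lambda_c,0)$, the operator $1+\sK_\theta\rho G^0_\theta\rho$ is invertible for all $|\theta|\leq2\vartheta$.

\begin{lemma}\label{lem.sector}
Assume that $|\arg q|\leq\vartheta/4$, that $\eps\neq0$, and that
\begin{equation}\label{eq.cases}
\big(|\theta|\leq2\vartheta\ \mbox{ and }\ \eps<0\big)\qquad\mbox{or}\qquad\big(\theta=i\vartheta\ \mbox{ and }\ -\tfrac\vartheta2\leq\arg\eps\leq\tfrac{3\pi}2\big)\,.
\end{equation}
Then $L_\theta-\eps:H^1_0\to H^{-1}$ has an inverse $G_\theta$ and, uniformly in operator norm,
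\[
\sG_\theta:=\rho\,G_\theta\rho=\rho\,G^0_\theta\rho+\eps\,(\rho\,G^0_\theta)(G^0_\theta\rho)+\cO(|\eps|^2)\,.
\]
\end{lemma}

\begin{proof}
In both cases, the numbers $e^{-2\theta}$, $qe^{-\theta}$ and $-\eps$ lie in a cone of opening at most $\pi-\vartheta/4$. Hence there is a real $\alpha$ such that, for all $u\in H^1_0$,
\[
\Re e^{i\alpha}\langle u,(L_\theta-\eps)u\rangle\geq c\big(\|u'\|^2+\|r^{-\frac12}u\|^2+|\eps|\|u\|^2\big)\,,
\]
with a uniform $c>0$. By the Lax--Milgram lemma, $G_\theta$ exists and $\|r^{-1/2}G_\theta r^{-1/2}\|\leq C$.

For $\tau\in\mathscr C_c^\infty(0,+\infty)$, we have $G^0_\theta\rho\tau\in H^1_0$. Applying $L_\theta-\eps$ to this function, we see that $G_\theta\rho=G^0_\theta\rho+\eps G_\theta G^0_\theta\rho$. This identity and its transpose give the expansion, with the remainder $\eps^2(\rho G^0_\theta)G_\theta(G^0_\theta\rho)$. The latter is $\cO(|\eps|^2)$ by \eqref{eq.G0}.
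\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.m}]
\emph{Construction of the extension.} If $\delta_0$ is small enough, Lemma \ref{lem.sector} shows that $1+\sK_\theta\sG_\theta$ has a uniformly bounded inverse in both cases of \eqref{eq.cases}. With $g_\theta=\rho^{-1}e^{\theta/2}\omega(e^\theta\cdot)$, we let
\[
m_\theta=\int_0^{+\infty}g_\theta\;\sG_\theta(1+\sK_\theta\sG_\theta)^{-1}g_\theta\dd r\,.
\]

Let $\lambda$ be real and $\eps<0$. The function $v$ in \eqref{eq.m} is the only solution in $H^1_0$ of $(\sL+\pr\omega)v=\omega$. Indeed, for any solution, $\rho^{-1}(L-\eps)v=g-\sK\rho v$ is in $L^2$ and solves $(1+\sK\sG)\tau=g$. For real $\theta$, the function $U_\theta^{-1}G_\theta\rho(1+\sK_\theta\sG_\theta)^{-1}g_\theta$ is also a solution, so that $m_\theta=m$. By holomorphy in $\theta$, we get $m_{i\vartheta}=m$.

Thus $m_{i\vartheta}$ extends $m$ to complex $\lambda$ and $-\frac\vartheta2<\arg\eps<\frac{3\pi}2$. Since $m$ is real for real $\lambda$ and $\arg\eps=\pi$, the Schwarz reflection principle gives the rest of the sector.

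\medskip
\emph{Proof of {\rm(a)}.} By Lemmas \ref{lem.K} and \ref{lem.sector}, $m$ is an affine function of $(\eps,t)$ up to $\cO(|\eps|^2+|t|^2)$. We identify the coefficients by taking $t$ real and $\eps<0$.

Let $\sL_c$ and $\sK_c$ denote the operators at $(\lambda_c,0)$, and let $v_c=u_c/c_0$. We have $(\sL_c+\pr\omega)v_c=\omega$ and $\langle\omega,v_c\rangle=1$. The function $v$ is in $H^2$, by its equation and Hardy's inequality. By symmetry,
\[
m-1=\langle(\sL_c-\sL)v_c,v\rangle=\Big\langle\rho^{-1}\Big(\eps-\frac tr\Big)v_c+(\sK_c-\sK)\rho v_c\,,\,\rho v\Big\rangle\,.
\]
Here $\rho^{-1}(1+1/r)v_c\in L^2$, by \eqref{eq.uc}, Proposition \ref{prop.Agmon} and Hardy's inequality. Moreover, $\rho v=\sG\tau$ tends to $\rho v_c$ in $L^2$. With \eqref{eq.FH}, we obtain
\[
c_0^2(m-1)=\eps\|\psi\|^2-t\langle\psi,W\psi\rangle+o(|\eps|+|t|)\,,
\]
and (a) follows.

\medskip
\emph{Proof of {\rm(b)}.} Let $\lambda$ be real. For $\eps\notin[0,+\infty)$, the operator $\sG$ is compact and holomorphic in $\eps$. By the analytic Fredholm theorem, \eqref{eq.m} remains valid for $0<\arg\eps\leq\pi$ outside a discrete set. There, $\sL v=(1-m)\omega$, and \eqref{eq.Feshbach} gives
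\[
\big(H(\lambda)+\tfrac12-\eps\big)Tv=\frac{1-m}{\sqrt2}\,\Omega\otimes\Omega\,,\qquad\langle\Omega\otimes\Omega,Tv\rangle=\sqrt2\,m\,.
\]
This proves the formula for the resolvent.

Let us check that \eqref{eq.m} also holds for $\arg\eps=0$, with the kernel \eqref{eq.G}. By \eqref{eq.Gcont} and Lemma \ref{lem.inv}, $1+\sK\sG$ is invertible there if $\delta_0$ is small. Fix $k_0>0$, and let $k\to k_0$ with $\Im k>0$. The kernel of $(L-k^2/2)^{-1}$ is given by \eqref{eq.G}, where $\varphi$ and $\chi$ are continued analytically in $k$. They are Whittaker functions. By \cite[\S13.19]{DLMF}, for $k$ near $k_0$ and $r\geq1$,
\[
|\varphi(r)|\leq Ce^{r\Im k}r^{|\Im\eta|}\,,\qquad|\chi(r)|\leq Ce^{-r\Im k}r^{|\Im\eta|}\,,
\]
with $C$ depending on $k_0$. The kernel is thus $\cO((rs)^{1/3})$ and converges pointwise. Hence $\sG$ converges in the Hilbert--Schmidt norm, and we can pass to the limit in \eqref{eq.m}.

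If $-\frac12+\eps$ is an eigenvalue in $\cH$, there is a non-zero $u\in\ker\sL$. Lemma \ref{lem.eig} gives $u=\langle\omega,u\rangle v$. Thus $\langle\omega,u\rangle\neq0$ and $m=1$.

\medskip
\emph{Proof of {\rm(c)}.} We insert $g=\tau+\sK\sG\tau$ in \eqref{eq.m} and get $m=\langle\tau,\sG\tau\rangle+\langle\sK\sG\tau,\sG\tau\rangle$. The last term is real. By \eqref{eq.ImG},
\[
\Im m=\frac{4\pi q}{e^{2\pi\eta}-1}\,\Big|\int_0^{+\infty}\varphi\,\rho\,\tau\dd r\Big|^2\,.
\]
By \eqref{eq.Gcont}, $\tau\to\tau_c$ in $L^2$. Since $\|e^Sg\|$ is bounded, Proposition \ref{prop.Agmon} shows that $\|e^S\tau\|\leq C$. Then, by Proposition \ref{prop.Green},
\[
\int_R^{+\infty}|\varphi\rho\tau|\dd r\leq C\|r^{\frac13}\rho\|_{L^2(R,+\infty)}\,,
\]
which tends to $0$ as $R\to+\infty$, uniformly in $(\lambda,\eps)$. On $(0,R)$, we have $\varphi\rho\to\varphi_c\rho$ in $L^2$. Therefore $c_0\int\varphi\rho\tau\to M$, and we conclude with Lemma \ref{lem.A}.
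\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

The assertion on $A$ is Lemma \ref{lem.A}.

\medskip
\emph{Proof of {\rm(ii)}.} Let $t$ be small with $-\frac\vartheta4<\arg t<2\pi+\frac\vartheta4$. The disc $|\eps-at|\leq\frac\vartheta8a|t|$ lies in the sector of Proposition \ref{prop.m}. By (a) and Rouch\'e's theorem, the function $D=c_0^2(m-1)$ has exactly one zero $\eps(t)$ in this disc. This zero is simple, depends holomorphically on $t$, and satisfies $\eps(t)=at+\cO(|t|^2)$. We let $F(t)=-\frac12+\eps(t)$.

For $t<0$, the number $\eps=E(\lambda_c+t)+\frac12$ is negative and tends to $0$ with $t$. It is a zero of $D$ by (b), so that $\eps=at+\cO(t^2)$ by (a). Hence $F(t)=E(\lambda_c+t)$ for $\arg t=\pi$.

For $\arg t=0$, (b) shows that $F(t)$ is a resonance. We write $\eps(t)=\eps_1+i\eps_2$. By (a) and the Cauchy estimates, $\partial_\eps D=1+\cO(t)$ on the segment from $\eps_1$ to $\eps(t)$. Thus
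\[
0=D(\lambda,\eps_1)+i\eps_2(1+\cO(t))\,.
\]
Taking the imaginary part and using (c), we find
\[
\Gamma(t)=-2\eps_2=\gamma\,e^{-2\pi q/\sqrt{2\eps_1}}\big(1+o(1)\big)\,.
\]
Since $q=q_c+t$ and $\eps_1=at+\cO(t^2)$, we have $2\pi q/\sqrt{2\eps_1}=b/\sqrt t+\cO(\sqrt t)$. This proves \eqref{eq.Gamow}.

\medskip
\emph{Proof of {\rm(i)}.} We use a dispersion relation, as was done for the anharmonic oscillator and the Stark effect in \cite{BW73,HS80}. Let $\delta_1=\delta/2$. The function $F$ is bounded, and its values on the two sides of $(0,\delta)$ are complex conjugate. Cauchy's formula on the slit disc gives, for $-\delta_1<t<0$,
\begin{equation}\label{eq.dispersion}
E(\lambda_c+t)=\frac1{2i\pi}\int_{|s|=\delta_1}\frac{F(s)}{s-t}\dd s-\frac1{2\pi}\int_0^{\delta_1}\frac{\Gamma(s)}{s-t}\dd s\,.
\end{equation}
The first term is holomorphic near $t=0$. In the second one, $s-t\geq s$ and $\Gamma$ vanishes faster than any power at $0$. Hence $E$ is smooth up to $\lambda_c$, and
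\[
e_n=-\frac1{2\pi}\int_0^{\delta_1}\frac{\Gamma(s)}{s^{n+1}}\dd s+\cO(\delta_1^{-n})\,.
\]
We have
\begin{equation}\label{eq.moment}
\int_0^{+\infty}e^{-b/\sqrt s}s^{-n-1}\dd s=2\,(2n-1)!\,b^{-2n}\,.
\end{equation}
For each fixed $s_1>0$, the region $s\geq s_1$ contributes only $\cO(s_1^{-n})$ to these two integrals. Thus \eqref{eq.Gamow} implies \eqref{eq.en}. Since $\gamma>0$, the series $\sum e_nt^n$ diverges for all $t\neq0$, and $E$ has no holomorphic extension near $\lambda_c$. If we had $\lambda_*>\lambda_c$, the sum of the $1/Z$ expansion would be such an extension.

\medskip
\emph{Proof of {\rm(iii)}.} For $\lambda>\lambda_c$, we have $H(\lambda)\geq-\frac12+tW$, which excludes eigenvalues in $(-\infty,-\frac12]$. For small positive $t$ and $\eps$, we have $\Im m>0$ by (c). By (b), $-\frac12+\eps$ is then not an eigenvalue in $\cH$.\qed

\section{Applications to perturbation series}\label{sec.4}

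\subsection{Large orders of the \texorpdfstring{$1/Z$}{1/Z} expansion}

The singularity at $\lambda_c$ contributes to $E_n$ the quantity
\[
E_n^{\mathrm{sing}}=-\frac\gamma3\sqrt{\frac\beta\pi}\;n^{-\frac56}\,e^{-\beta n^{1/3}}\lambda_c^{-n}\,,\qquad\beta=3\Big(\frac{b^2}{4\lambda_c}\Big)^{\frac13}\,,
\]
in the following sense.

\begin{proposition}\label{prop.largeorder}
We have
\[
\limsup_{n\to+\infty}|E_n/E_n^{\mathrm{sing}}|\geq1\,.
\]
In particular, \eqref{eq.BFHM} is false. If we assume that $E$ extends holomorphically to a neighborhood of $\{|\lambda|\leq\lambda_c\}\setminus\{\lambda_c\}$, then $E_n\sim E_n^{\mathrm{sing}}$.
\end{proposition}

The assumption in the last sentence is supported by the computations of \cite{BFHM90}. The first two assertions do not depend on it.

\begin{proof}
Assume that $|E_n|\leq\nu|E_n^{\mathrm{sing}}|$ for all large $n$. We must show that $\nu\geq1$. The series $\sum E_n\lambda^n$ and all its derivatives converge uniformly on $[0,\lambda_c]$, so that $e_j=\sum_{n\geq j}\binom njE_n\lambda_c^{n-j}$. For large $j$, we get
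\[
|e_j|\leq\frac{\nu\gamma}3\sqrt{\frac\beta\pi}\,\frac1{j!\,\lambda_c^j}\sum_{n\geq1}n^{j-\frac56}e^{-\beta n^{1/3}}\,.
\]
The summand is unimodal, and its maximum is negligible compared with its integral as $j\to+\infty$. This integral equals $3\,(3j-\frac12)!\,\beta^{-3j-1/2}$, where the factorial denotes Euler's function. By Stirling's formula,
\[
\frac{(3j-\frac12)!}{j!\,(2j-1)!}\sim\frac1{\sqrt\pi}\Big(\frac{27}4\Big)^j\,.
\]
Since $\lambda_c\beta^3=\frac{27}4b^2$, we obtain
\[
|e_j|\leq(\nu+o(1))\frac\gamma\pi\,\frac{(2j-1)!}{b^{2j}}\,,
\]
and \eqref{eq.en} forces $\nu\geq1$.

Under the additional assumption, Theorem \ref{thm.main}(ii) and compactness show that $E$ extends to a disc of radius larger than $\lambda_c$, slit along $[\lambda_c,+\infty)$. For some $\delta_2\in(0,1)$, Cauchy's formula gives
\[
E_n=-\frac1{2\pi}\int_0^{\delta_2}\frac{\Gamma(s)}{(\lambda_c+s)^{n+1}}\dd s+\cO\big((\lambda_c+\delta_2)^{-n}\big)\,.
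\]
We let $s=s_n\sigma$ with $s_n=\frac13\lambda_c\beta n^{-2/3}$. Uniformly for $0<\sigma\leq7$,
\[
\frac b{\sqrt s}+(n+1)\ln\Big(1+\frac s{\lambda_c}\Big)=\frac\beta3n^{\frac13}\big(2\sigma^{-\frac12}+\sigma\big)+o(1)\,.
\]
For $\sigma\geq7$, the left-hand side is at least $\frac\beta6n^{1/3}\sigma$, so this region is negligible. The function $2\sigma^{-1/2}+\sigma$ attains its minimum $3$ at $\sigma=1$, with second derivative $\frac32$. By \eqref{eq.Gamow} and Laplace's method,
\[
E_n\sim-\frac\gamma{2\pi}\,\lambda_c^{-n-1}s_n\sqrt{\frac{4\pi}{\beta n^{1/3}}}\;e^{-\beta n^{1/3}}=E_n^{\mathrm{sing}}\,.\qedhere
\]
\end{proof}

\subsection{The divergent series at the critical charge}

Although it diverges, the Taylor series at $\lambda_c$ determines the energy. The argument is the classical Cauchy--Heine construction.

\begin{proposition}
There exist $C,\delta_3>0$ such that, for all $n\geq1$,
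\[
\Big|F(t)-\sum_{j<n}e_jt^j\Big|\leq C^n(2n)!\,|t|^n\qquad\mbox{ when }\ 0<|t|\leq\delta_3\,,\quad-\delta_3\leq\arg t\leq2\pi+\delta_3\,.
\]
No other holomorphic function on this sector satisfies such estimates.
\end{proposition}

\begin{proof}
The jump $\Delta(t)=F(t)-F(e^{2i\pi}t)$ is holomorphic and bounded for $0<|t|\leq\delta/2$ and $|\arg t|\leq\delta/2$. It is $\cO(e^{-b/\sqrt t})$ for $t>0$. Let $w=t^{-1/2}$. The function
\[
\Delta(t)\exp\big(b(1\pm i\cot(\delta/4))w\big)
\]
is of exponential type in the region $\{|w|\geq\sqrt{2/\delta},\ 0\leq\pm\arg w\leq\delta/4\}$, and it is bounded on the boundary. By the Phragm\'en--Lindel\"of principle, it is bounded in this region. Hence $\Delta(t)=\cO(e^{-c/\sqrt{|t|}})$ for $|\arg t|\leq\delta/4$, with some $c>0$.

We now write Cauchy's formula as in \eqref{eq.dispersion}, with the slit rotated by $\alpha=\pm\delta/4$. For $\alpha<\arg t<2\pi+\alpha$, the function $F$ is the sum of a function holomorphic near $0$ and of
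\[
\frac1{2i\pi}\int_0^{\delta_1e^{i\alpha}}\frac{\Delta(s)}{s-t}\dd s\,.
\]
When $t$ makes an angle at least $\delta/8$ with the slit, we have $|s-t|\geq c|s|$. We expand $(s-t)^{-1}$ to order $n$, and we bound the remainder by \eqref{eq.moment} with $c$ in place of $b$. The coefficients are the $e_j$, as one sees by taking $t<0$. The two choices of $\alpha$ cover the required sector.

Finally, optimizing in $n$ shows that the difference of two functions satisfying these estimates is $\cO(e^{-c|w|})$. This holds on a sector of opening larger than $\pi$ in the variable $w$, so the difference vanishes by Watson's uniqueness theorem, see \cite[Chapter VIII]{Hardy}.
\end{proof}

\end{document}
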